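\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,theorem}

\newcommand{\bfSig}{\mathbf{\Sigma}}
\newcommand{\bfPi}{\mathbf{\Pi}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Rw}{\mathbb{R}^\omega}
\newcommand{\Nk}[1]{\mathbb{N}\langle#1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theorembodyfont{\normalfont}
\newtheorem{definition}[lemma]{Definition}

\newenvironment{proof}{{\noindent\bf Proof.}}{\hspace*{\fill}$\Box$\par\bigskip}
\newenvironment{proof*}[1]{{\noindent\bf Proof} (#1){\bf.}}{\hspace*{\fill}$\Box$\par\bigskip}

\begin{document}

\title{The Complexity of Homeomorphism of Polish Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
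\maketitle

\begin{abstract}
We prove that homeomorphism of Polish spaces is a complete $\bfSig^1_2$ equivalence relation
under Borel reducibility, and that this holds already for closed subsets of the Baire space.
We also prove that topological embeddability of Polish spaces is a complete $\bfSig^1_2$ quasi-order.
Both results extend through the hyperprojective hierarchy. In particular, for every countable ordinal $\alpha$,
the homeomorphism relations of $\bfPi^1_\alpha$ families of spaces are exactly the
$\bfSig^1_{\alpha+2}$ equivalence relations.
The proofs start from the description of hyperprojective sets by continuous functionals
due to Schr\"oder and Selivanov.
\end{abstract}

\section{Introduction}\label{sec:intro}

A central notion of Invariant Descriptive Set Theory \cite{ga09} is {\em Borel reducibility}
of equivalence relations. It compares classification problems by asking whether the objects
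of one problem can serve as explicit complete invariants for the other
(see Subsection~\ref{sub:borel} for the definitions).
The exact complexity is known for several ways of classifying Polish spaces.
Isometry of Polish metric spaces is complete among the orbit equivalence relations of
Polish group actions \cite{gk03}, and by a theorem of Zielinski \cite{zi16} so is homeomorphism of compact
metrizable spaces. Homeomorphism of zero-dimensional compacta is as complex as isomorphism of countable graphs
\cite{cg01}. Ferenczi, Louveau and Rosendal \cite{flr09} showed that uniform homeomorphism of
Polish metric spaces is a complete analytic equivalence relation.

The most basic problem of this kind, the classification of all Polish spaces up to homeomorphism,
has remained open (see \cite{gk03,ga09,flr09} for background).
A homeomorphism is determined by its values on a countable dense set, but it is a coanalytic
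condition that given values extend to a continuous function on the whole space.
So the evident upper bound is $\bfSig^1_2$, and the question is whether it is attained.
The closest earlier results that we know of are two lower bounds.
Kulikov \cite{ku} showed that the relation is not Borel reducible to an orbit equivalence relation.
Harrison-Trainor and Haydar \cite{hh24} showed that the set of homeomorphic copies of the real line is
$\bfPi^1_1$-complete, so that the relation is not analytic.
To our knowledge, $\bfSig^1_2$-completeness has not been established even for the set of homeomorphic pairs.

In this paper we show that every $\bfSig^1_2$ equivalence relation is Borel reducible to homeomorphism
of closed subsets of the Baire space. This solves the problem, both for all Polish spaces and for
the zero-dimensional ones. The same construction shows that topological embeddability of Polish spaces
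is a complete $\bfSig^1_2$ quasi-order; for compact spaces it is a complete analytic quasi-order
by \cite{lr05}. We prove the corresponding results for $\bfPi^1_\alpha$ spaces for all countable
ordinals $\alpha$, the Polish spaces being the case $\alpha=0$. We also obtain a single Polish space whose
homeomorphism class is $\bfSig^1_2$-complete, and an effective version of the main theorem.
All proofs are in ZFC.

The starting point is an idea of Schr\"oder and Selivanov \cite{scs15a,scs15b}, which has roots
in the work of Kreisel and Normann on continuous functionals \cite{kr59,no81}.
If a point lies outside a continuous image of a space $Q$, then this is witnessed by a continuous
functional $Q\to\omega$. Thus one existential quantifier over such functionals does the work of two alternating quantifiers.
They use this to locate function spaces in the hyperprojective hierarchy.
We use it in a different way. If a space contains a closed copy of $Q$, then a homeomorphism
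has to keep certain discrete sets away from this copy, and the margin by which it does so
is a continuous functional on $Q$. We build spaces in which this functional has to be a witness
of the above kind. To pass from sets to equivalence relations we use
distance functions of compact relations, in the manner of Rosendal's proof \cite{ro05} that $\ell_\infty$ induces
a complete $K_\sigma$ equivalence relation.

Section~\ref{sec:prelim} collects the known facts that we need.
In Section~\ref{sec:pres} we give a normal form for hyperprojective quasi-orders.
In Section~\ref{sec:col} we realize any such quasi-order by spaces whose isolated points carry colours,
and in Section~\ref{sec:top} we remove the colours.
The main theorems are proved in Section~\ref{sec:main}.
In Section~\ref{sec:final} we show that they fail for $\sigma$-compact spaces and mention a case that we leave open.

\section{Notation and preliminaries}\label{sec:prelim}

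\subsection{Notation}

We write $\calN=\omega^\omega$ for the Baire space, $\calC=2^\omega$ for the Cantor space and
$\calH=[0,1]^\omega$ for the Hilbert cube. The set of finite words over $\omega$ is $\omega^*$,
the length of a word $s$ is $|s|$, and $s\sqsubseteq z$ means that $s$ is an initial segment of the
word or sequence $z$. The initial segment of $z$ of length $n$ is $z|n$.
For $p=(x,y,w)\in\calC^3$ we put $p|n:=(x|n,y|n,w|n)$.
The sections of a set $A\subseteq T\times Z$ are denoted by $A_a:=\{\xi\in Z\mid (a,\xi)\in A\}$.

A {\em quasi-order} is a reflexive and transitive relation.
An {\em embedding} is a homeomorphism onto a subspace.
We write $X\cong Y$ if the spaces $X$ and $Y$ are homeomorphic, and $X\preceq Y$ if $X$ embeds into $Y$.

\subsection{Polish spaces and Borel reducibility}\label{sub:borel}

Our reference for Descriptive Set Theory is \cite{ke95}.
For a Polish space $Z$, let $\calF(Z)$ be the set of closed subsets of $Z$ with the Effros Borel structure,
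which is generated by the sets $\{X\mid X\cap U\neq\emptyset\}$ for open $U\subseteq Z$.
This is a standard Borel space, and the membership relation is a Borel subset of $\calF(Z)\times Z$.
Every Polish space is homeomorphic to an element of $\calF(\Rw)$, and every zero-dimensional Polish space to
an element of $\calF(\calN)$. As usual, we take $\calF(\Rw)$ and $\calF(\calN)$ as the spaces
of all Polish spaces and of all zero-dimensional Polish spaces.

Let $R$ and $R'$ be binary relations on standard Borel spaces. Then $R$ is {\em Borel reducible} to $R'$
if there is a Borel function $f$ with $xRy\Leftrightarrow f(x)R'f(y)$.
A $\bfSig^1_2$ equivalence relation (resp.\ quasi-order) is {\em complete} if every
$\bfSig^1_2$ equivalence relation (resp.\ quasi-order) is Borel reducible to it.
It suffices to check this for relations on $\calC$: any standard Borel space is isomorphic
to a Borel subset of $\calC$, and a relation on this subset can be extended by equality.

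\subsection{Hyperprojective sets and continuous functionals}

We index the hyperprojective hierarchy as in \cite{scs15b}, and need it only in Polish spaces.
The class $\bfSig^1_0$ consists of the $F_\sigma$ sets, $\bfPi^1_\alpha$ of the complements of
$\bfSig^1_\alpha$ sets, and $\bfSig^1_{\alpha+1}$ of the projections of $\bfPi^1_\alpha$ sets along $\calN$.
For a countable limit ordinal $\lambda$, the class $\bfSig^1_\lambda$ consists of the projections of
countable intersections of sets from lower levels.
Thus the $\bfPi^1_0$ subsets of a Polish space are its Polish subspaces, and the finite non-zero levels are the
usual projective classes.

We use the standard closure properties without mention.
All levels are closed under finite unions, finite intersections and continuous preimages, and
$\bfSig^1_\alpha\cup\bfPi^1_\alpha\subseteq\bfPi^1_{\alpha+1}$.
For $\alpha>0$ both classes contain the Borel sets, $\bfSig^1_\alpha$ is closed under existential
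quantification over Polish spaces, and $\bfPi^1_\alpha$ is closed under universal quantification.
A $\bfPi^1_\alpha$ subset of a Polish subspace of $Z$ is $\bfPi^1_\alpha$ in $Z$.

The spaces of continuous functionals of countable types are given by $\Nk{0}=\omega$,
$\Nk{\alpha+1}=\omega^{\Nk{\alpha}}$ and $\Nk{\lambda}=\prod_{\alpha<\lambda}\Nk{\alpha}$,
with exponentials and products formed in the category of sequential spaces.
All that we need about them is the following part of Theorems 6.1 and 6.4 in \cite{scs15b}.
The case $\alpha=0$ is classical.

\begin{theorem}\label{th:scs}
Let $\alpha$ be a countable ordinal.
\begin{enumerate}
\item Every non-empty $\bfSig^1_{\alpha+1}$ subset of $\calN$ is a continuous image of $\Nk{\alpha+1}$.
\item The space $\Nk{\alpha+1}$ is a continuous image of a set $D_{\alpha+1}\in\bfPi^1_\alpha(\calN)$,
where $D_1=\calN$.
\end{enumerate}
\end{theorem}

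\section{Presentations of hyperprojective quasi-orders}\label{sec:pres}

Here we bring a quasi-order into a form in which it can be checked by countably many numerical inequalities.

\begin{definition}\label{d:pres}
Let $Q\subseteq\calN$, and let $\{V_s\}_{s\in\omega^*}$ be a family of clopen subsets of $\calC^3$
such that $V_t\subseteq V_s$ whenever $s\sqsubseteq t$.
A point $p\in\calC^3$ is a {\em witness} if for every $z\in Q$ there is an $n$ with $p\notin V_{z|n}$.
We call $(Q,\{V_s\})$ a {\em presentation} of a quasi-order $R$ on $\calC$ if, for all $x,y\in\calC$,
\[
 xRy\iff (x,y,w)\text{ is a witness for some }w\in\calC.
\]
\end{definition}

With a witness $p$ we associate the continuous functional
\[
 F_p\colon Q\to\omega,\qquad F_p(z):=\min\{n\mid p\notin V_{z|n}\}.
\]

\begin{proposition}\label{p:pres}
Every $\bfSig^1_{\alpha+2}$ quasi-order $R$ on $\calC$ has a presentation with $Q=D_{\alpha+1}$.
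\end{proposition}

\begin{proof}
Since $\calN$ is homeomorphic to a proper $G_\delta$ subset of $\calC$, the relation $R$ is the projection
to the first two coordinates of a set $W\in\bfPi^1_{\alpha+1}(\calC^3)$ with $W\neq\calC^3$.
The space $\calC^3$ embeds into $\calN$. So Theorem~\ref{th:scs} gives a continuous function
$\varphi\colon Q\to\calC^3$ with range $\calC^3\setminus W$. For a word $s$ of length $n$ let
\[
 V_s:=\{p\in\calC^3\mid p|n=\varphi(z)|n\text{ for some }z\in Q\text{ with }s\sqsubseteq z\}.
\]
These sets are clopen and decrease as $s$ is extended. By continuity of $\varphi$ we have
$\bigcap_nV_{z|n}=\{\varphi(z)\}$ for each $z\in Q$. Hence the witnesses are exactly the elements of $W$.
\end{proof}

From here to the end of Section~\ref{sec:top} we fix a quasi-order $R$ on $\calC$ and a presentation
$(Q,\{V_s\})$ of $R$.

\begin{definition}\label{d:test}
A {\em test} is a pair $(c,L)$ of a continuous function $c\colon\calC\to\omega$ and a finite set
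$L\subseteq\omega^*$ such that
\[
 \{(a,b,w)\in\calC^3\mid c(a)>c(b)+1\}\subseteq\bigcup_{s\in L}V_s .
\]
\end{definition}

There are only countably many tests, because each $c$ depends on finitely many coordinates.
The next proposition recovers $R$ from them.

\begin{proposition}\label{p:crit}
Let $x,y\in\calC$ and $k\in\omega$. Let $S\subseteq\omega^*$ be such that every $z\in Q$ has an initial
segment outside $S$. If $c(x)\leq c(y)+k$ for every test $(c,L)$ with $L\cap S=\emptyset$, then $xRy$.
\end{proposition}

For the proof we need a lemma on compact relations. It is here that we follow the idea from \cite{ro05}
mentioned in the introduction.

\begin{lemma}\label{l:chain}
Let $P\subseteq\calC^2$ be compact and reflexive, let $x,y\in\calC$ and $k\in\omega$.
Suppose that $c(x)\leq c(y)+k$ for every continuous $c\colon\calC\to\omega$ which satisfies
$c(a)\leq c(b)+1$ for all $(a,b)\in P$.
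Then there are $a_0,\dots,a_k$ with $a_0=x$, $a_k=y$ and $(a_j,a_{j+1})\in P$ for all $j<k$.
\end{lemma}

\begin{proof}
Let $P_n$ be the set of pairs $(a,b)$ such that $a|n=a'|n$ and $b|n=b'|n$ for some $(a',b')\in P$.
The relations $P_n$ are clopen and reflexive, and they decrease to $P$.
Call $(a_0,\dots,a_l)$ an {\em $n$-chain of length $l$ from $a_0$} if $a_l|n=y|n$ and
$(a_j,a_{j+1})\in P_n$ for all $j<l$.
Let $c_n(a)$ be the least $l\leq k$ for which there is an $n$-chain of length $l$ from $a$, and let
$c_n(a):=k+1$ if there is no such $l$.

The value $c_n(a)$ depends only on $a|n$, so $c_n$ is continuous.
If $(a,b)\in P$, then any $n$-chain from $b$ can be prefixed by $a$, so $c_n(a)\leq c_n(b)+1$.
Since $c_n(y)=0$, the hypothesis gives $c_n(x)\leq k$. By reflexivity of $P_n$ there is an $n$-chain
of length exactly $k$ from $x$. The sets of such chains, for $n\in\omega$, form a decreasing sequence
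of non-empty compact subsets of $\calC^{k+1}$. Any element of their intersection is as required.
\end{proof}

\begin{proof*}{Proposition~\ref{p:crit}}
The set $K:=\calC^3\setminus\bigcup_{s\notin S}V_s$ is compact. By the assumption on $S$, all its elements are
witnesses. Therefore
\[
 P:=\{(a,b)\in\calC^2\mid a=b\text{ or }(a,b,w)\in K\text{ for some }w\}
\]
is a compact reflexive relation contained in $R$.

Let $c\colon\calC\to\omega$ be continuous with $c(a)\leq c(b)+1$ for all $(a,b)\in P$.
The set $\{(a,b,w)\mid c(a)>c(b)+1\}$ is compact and disjoint from $K$, so it is covered by finitely many sets
$V_s$ with $s\notin S$. Thus there is a test $(c,L)$ with $L\cap S=\emptyset$, and we get $c(x)\leq c(y)+k$.
By Lemma~\ref{l:chain}, a finite chain of $P$-steps leads from $x$ to $y$.
Since $R$ is a quasi-order, $xRy$.
\end{proof*}

\section{Coloured spaces}\label{sec:col}

Here we assign to each $x\in\calC$ a space $M_x$ in which every isolated point has a colour.
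The spaces $M_x$ differ only in a closed discrete part, which contains $c(x)$ points for every test $(c,L)$.
A surplus of such points can be absorbed by the rest of the space in two ways.
A bounded surplus can be shifted along a convergent sequence.
An arbitrary surplus can be stored at one of the words in $L$, provided that the words so used
do not accumulate at $Q$.

A {\em site} is either a word $s\in\omega^*$ or one of the new symbols $*,r_0,r_1,\dots$.
A {\em colour} is either a test or a site different from $*$. The set of colours is countably infinite.
For $x\in\calC$, a site $\sigma$ and a colour $i$, let
\[
 m_x(\sigma,i):=\left\{
 \begin{array}{cl}
  1 & \text{if } i=\sigma,\\
  1 & \text{if $i$ is a test and $\sigma=r_k$ for some $k$},\\
  \omega & \text{if $i=(c,L)$ is a test and $\sigma\in L$},\\
  c(x) & \text{if $i=(c,L)$ is a test and $\sigma=*$},\\
  0 & \text{otherwise.}
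 \end{array}\right.
\]

\begin{definition}\label{d:M}
A {\em token} of $M_x$ is a triple $(\sigma,i,j)$ with $j<m_x(\sigma,i)$. We say that it lies {\em at} $\sigma$
and has {\em colour} $i$. The space $M_x$ is the disjoint union of the set of tokens, the set $Q$ and
one more point $\infty$. A basis of its topology consists of the singletons of tokens and the sets
\begin{align*}
 U_s&:=\{z\in Q\mid s\sqsubseteq z\}\cup\{\text{tokens at words }t\text{ with }s\sqsubseteq t\}
   &&(s\in\omega^*),\\
 U^k&:=\{\infty\}\cup\{\text{tokens at sites }r_l\text{ with }l\geq k\} &&(k\in\omega).
\end{align*}
A function $M_x\to M_y$ {\em preserves colours} if it sends every token to a token of the same colour.
\end{definition}

The basic sets are clopen and separate points, so $M_x$ is a zero-dimensional separable metrizable space.
The sets $U_s$ and $U^k$ do not depend on $x$, and the tokens at $*$ form a closed discrete set.

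For each site $\sigma\neq*$ there is exactly one token of colour $\sigma$. We call it the {\em marker} at $\sigma$.
The markers at the words $z|n$ converge to $z$ for every $z\in Q$, and the markers at $r_k$ converge to $\infty$.
Hence the tokens are exactly the isolated points of $M_x$. Moreover, every continuous colour-preserving function
$M_x\to M_y$ fixes the markers, and therefore it fixes $Q\cup\{\infty\}$ pointwise.

\begin{theorem}\label{th:col}
Let $x,y\in\calC$.
\begin{enumerate}
\item There is a colour-preserving embedding $M_x\to M_y$ iff $xRy$.
\item There is a colour-preserving homeomorphism $M_x\to M_y$ iff $xRy$ and $yRx$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $h\colon M_x\to M_y$ be a colour-preserving embedding, and let $B$ be the set of tokens of $M_x$ at $*$.
No point of $Q\cup\{\infty\}$ is in the closure of $B$. Since $h$ is an embedding and fixes these points,
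none of them is in the closure of $h(B)$.
So there is a $k$ with $h(B)\cap U^k=\emptyset$, and for every $z\in Q$ there is an $n$ with
$h(B)\cap U_{z|n}=\emptyset$.
Let $S$ be the set of words at which some token of $h(B)$ lies.
Then every $z\in Q$ has an initial segment outside $S$.

Let $(c,L)$ be a test with $L\cap S=\emptyset$. The set $B$ contains $c(x)$ tokens of colour $(c,L)$.
Their images are distinct tokens of the same colour, and they lie neither at a word in $L$ nor
at a site $r_l$ with $l\geq k$. So they lie at the sites $*,r_0,\dots,r_{k-1}$, where $M_y$ has
$c(y)+k$ tokens of this colour in total. Hence $c(x)\leq c(y)+k$.
By Proposition~\ref{p:crit}, $xRy$.
If $h$ is a homeomorphism, then $h^{-1}$ also preserves colours, and so $yRx$.
This proves the implications from left to right.

Now let $xRy$, and choose a witness $p=(x,y,w)$. For every test $i=(c,L)$ with $c(x)>c(y)$ we define a bijection
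from the tokens of colour $i$ in $M_x$ onto the tokens of colour $i$ in $M_y$.
\begin{itemize}
\item[(a)] Let $c(x)=c(y)+1$. Send the token $(*,i,c(y))$ to $(r_0,i,0)$, and send $(r_k,i,0)$ to
$(r_{k+1},i,0)$ for all $k$. Fix the other tokens of colour $i$.
\item[(b)] Let $c(x)>c(y)+1$. By Definition~\ref{d:test} we can choose $s\in L$ with $p\in V_s$.
In both spaces, the tokens of colour $i$ that lie at $*$ or at $s$ form a countably infinite set.
Take any bijection between these two sets, and fix the other tokens of colour $i$.
\end{itemize}
Every point of $M_x$ not covered by (a) or (b) is also a point of $M_y$, and we send it to itself.
This defines a colour-preserving injection $h\colon M_x\to M_y$. Its range omits only some tokens at $*$,
whose colours are tests $(c,L)$ with $c(x)<c(y)$.

If also $yRx$, choose a witness $p'=(y,x,w')$ and modify $h$ on the colours $(c,L)$ with $c(x)<c(y)$.
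For each of them, use the inverse of the bijection given by (a) or (b) with $y,x,p'$ in place of $x,y,p$.
The modified function $h$ is a bijection.

In both cases it remains to check that $h$ and $h^{-1}$ are continuous at the points of $Q\cup\{\infty\}$.
Let $z\in Q$. Put $n:=F_p(z)$ in the first case and $n:=\max\{F_p(z),F_{p'}(z)\}$ in the second.
If $z|n\sqsubseteq s$, then $V_s\subseteq V_{z|n}$ contains none of the chosen witnesses, so $s$ is never used in (b).
Hence $h$ is the identity on the neighbourhood $U_{z|n}$ of $z$.
Finally, $h$ and $h^{-1}$ send a token at $r_{k+1}$ to a token at $r_k$, $r_{k+1}$ or $r_{k+2}$.
So both map $U^{k+1}$ into $U^k$ for every $k$, and they are continuous at $\infty$.
\end{proof}

\section{From coloured spaces to topological spaces}\label{sec:top}

Here we replace each token by a compact space from which its colour can be read off.
We fix an enumeration of the colours and identify them with the natural numbers.

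Let $\bK=\{K_i\}_{i\in\omega}$ be a sequence of non-empty compact metrizable spaces.
The set $M_x[\bK]$ is obtained from $M_x$ by replacing every token $t$ of colour $i$ by the {\em block}
$\{t\}\times K_i$. Let $\rho\colon M_x[\bK]\to M_x$ send each block to its token and fix $Q\cup\{\infty\}$.
As a basis of $M_x[\bK]$ we take the open subsets of the blocks and the $\rho$-preimages of open sets.
Then $\rho$ is a continuous open surjection.

A colour-preserving embedding $h\colon M_x\to M_y$ lifts to the function $M_x[\bK]\to M_y[\bK]$ that fixes
$Q\cup\{\infty\}$ and sends $(t,\xi)$ to $(h(t),\xi)$. This function maps blocks homeomorphically
onto blocks, and it maps $\rho^{-1}(U)$ onto $\rho^{-1}(h(U))$ for each $U\subseteq M_x$.
So it is an embedding, and it is a homeomorphism if $h$ is.

We first check that the new spaces depend on $x$ in a simple way.

\begin{lemma}\label{l:family}
Let $Q\in\bfPi^1_\alpha(\calN)$. There are a Polish space $Z$, a clopen set $\Theta\subseteq\calC\times Z$
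and a set $Z'\in\bfPi^1_\alpha(Z)$ such that $M_x[\bK]$ is the subspace $\Theta_x\cap Z'$ of $Z$ for every $x\in\calC$.
If $Q=\calN$, then $Z'=Z$. If all $K_i$ are zero-dimensional, then so is $Z$.
\end{lemma}

\begin{proof}
Define $M$ like $M_x$, with the same colours, but with $\calN$ in place of $Q$ and with tokens $(*,i,j)$
for all tests $i$ and all $j\in\omega$. Let $Z:=M[\bK]$.
The blocks are clopen in $Z$, and the remaining points have bases of clopen neighbourhoods.
So $Z$ is a countably based regular $T_1$-space, hence metrizable, and it is zero-dimensional if the blocks are.
It is the union of two Polish subspaces, namely the sum of the blocks and $\calN\cup\{\infty\}$.
Thus it is $G_\delta$ in its completion, and so it is Polish.

Let $Z':=(Z\setminus\calN)\cup Q$. Let $\Theta$ consist of the pairs $(x,\xi)$ such that $\xi$ does not
belong to the block of a token $(*,(c,L),j)$ with $j\geq c(x)$.
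The blocks at $*$ form a discrete family of clopen sets and the functions $c$ are continuous,
so $\Theta$ is clopen. The remaining assertions follow from the definitions.
\end{proof}

We use two choices of blocks. The first is a device familiar from the theory of countable Boolean algebras:
a countable compact space is attached to one point of a Cantor set. Let
\[
 K_i:=\{0,2\}^\omega\cup\{\xi\in\{0,1\}^\omega\mid \xi\text{ contains at most $i+1$ ones}\}\subseteq\calN,
\]
and let $X_x:=M_x[\bK]$ for this sequence.

\begin{proposition}\label{p:homeo}
For all $x,y\in\calC$, we have $X_x\cong X_y$ iff $xRy$ and $yRx$.
\end{proposition}

\begin{proof}
The implication from right to left follows by lifting the homeomorphism from Theorem~\ref{th:col}(2).
For the converse it suffices, by the same theorem, to recover $M_x$ and its colouring from the topology of $X_x$.

Let $O$ be the open set of those points of $X_x$ that have a countable neighbourhood.
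Every neighbourhood of a point of $Q\cup\{\infty\}$ contains the block of some marker, so these points are not in $O$.
In a block $\{t\}\times K_i$, the set $O$ consists of the points $(t,\xi)$ such that $\xi$ contains a one.
Hence the boundary of $O$ consists of $Q\cup\{\infty\}$ and the points $(t,0^\omega)$, and $\rho$ maps this
boundary homeomorphically onto $M_x$.

Let $t$ have colour $i$. If $\xi\in K_i$ contains exactly $l\geq1$ ones, then $(t,\xi)$ has Cantor--Bendixson rank
$i+1-l$ in $O$. So $i$ is the largest number $j$ such that $(t,0^\omega)$ is a limit of points of rank $j$ in $O$.
It follows that any homeomorphism $X_x\to X_y$ induces a colour-preserving homeomorphism $M_x\to M_y$.
\end{proof}

Any two uncountable zero-dimensional Polish spaces embed into each other, so for embeddability we need other blocks.
Let $Y_x$ be the space obtained from $M_x$ by using the closed connected orientable surface of genus $i$
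as the block of colour $i$.

\begin{proposition}\label{p:emb}
For all $x,y\in\calC$, we have $Y_x\preceq Y_y$ iff $xRy$.
\end{proposition}

\begin{proof}
If $xRy$, we lift the embedding from Theorem~\ref{th:col}(1).
Conversely, let $g\colon Y_x\to Y_y$ be an embedding. Since $M_y$ is zero-dimensional, the connected components
of $Y_y$ are the blocks and the points of $Q\cup\{\infty\}$. So $g$ maps each block into a block.
The image is compact, and it is open by invariance of domain. Hence $g$ maps each block onto a block,
which must have the same genus. In particular, $g$ maps the block of each marker onto itself,
and by continuity it fixes $Q\cup\{\infty\}$ pointwise.

Thus there is a colour-preserving injection $h\colon M_x\to M_y$ with $h\rho=\rho g$, and
$g(\rho^{-1}(U))=\rho^{-1}(h(U))$ for all $U\subseteq M_x$.
Since $g$ is an embedding and both maps $\rho$ are continuous open surjections, $h$ is an embedding.
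By Theorem~\ref{th:col}(1), $xRy$.
\end{proof}

\section{The complexity of homeomorphism and embeddability}\label{sec:main}

In this section we prove the main results. We begin with the upper bound, which is a routine count of quantifiers.

\begin{proposition}\label{p:upper}
Let $T$ be a Polish space, and let $A\subseteq T\times\calH$ be such that both $A$ and its complement are
$\bfPi^1_{\alpha+1}$. Then the relations $A_a\cong A_b$ and $A_a\preceq A_b$ on $T$ are $\bfSig^1_{\alpha+2}$.
\end{proposition}

\begin{proof}
Let $G$ range over the Polish space of compact subsets of $\calH^2$.
The set of pairs $(G,\xi)$ for which the section $G_\xi$ is a singleton is $G_\delta$.
On this set the unique element $f_G(\xi)$ of $G_\xi$ depends continuously on $(G,\xi)$,
because the graph of this function is closed and $\calH$ is compact. Let $\Psi(G,a,b)$ be the statement
\[
 \forall\xi\in A_a\;\big(G_\xi\text{ is a singleton and }\forall\eta\in G_\xi\;(\eta\in A_b)\big).
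\]
It is $\bfPi^1_{\alpha+1}$, and it says that $f_G$ restricts to a continuous function $A_a\to A_b$.
We claim that
\begin{align*}
 A_a\cong A_b&\iff\exists G\,\big(\Psi(G,a,b)\wedge\Psi(G^{-1},b,a)\big),\\
 A_a\preceq A_b&\iff\exists G\,\big(\Psi(G,a,b)\wedge
   \forall\xi\in A_a\,\forall\xi',\eta\;((\xi,\eta),(\xi',\eta)\in G\rightarrow\xi'=\xi)\big).
\end{align*}
From left to right, let $G$ be the closure of the graph of the homeomorphism or embedding.
From right to left, $f_{G^{-1}}$ is defined on $f_G(A_a)$ and is a continuous inverse of $f_G$ there;
in the first line we also get $f_G(A_a)=A_b$. Both right-hand sides are $\bfSig^1_{\alpha+2}$.
\end{proof}

Now we can determine the complexity of the two relations for Polish spaces.

\begin{theorem}\label{th:polish}
\begin{enumerate}
\item Homeomorphism is a complete $\bfSig^1_2$ equivalence relation, both on the space $\calF(\Rw)$ of
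Polish spaces and on the space $\calF(\calN)$ of zero-dimensional Polish spaces.
\item Topological embeddability is a complete $\bfSig^1_2$ quasi-order on $\calF(\Rw)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Regard $\Rw$ and $\calN$ as subspaces of $\calH$, and give $\calF(\Rw)$ and $\calF(\calN)$ Polish topologies
generating their Borel structures. The membership relations are Borel, so the relations in the theorem
are $\bfSig^1_2$ by Proposition~\ref{p:upper} with $\alpha=0$.

Let $R$ be a $\bfSig^1_2$ equivalence relation on $\calC$. By Proposition~\ref{p:pres} it has a presentation with
$Q=\calN$. By Lemma~\ref{l:family}, the spaces $X_x$ are the sections of a clopen set
$\Theta\subseteq\calC\times Z$, where $Z$ is a zero-dimensional Polish space.
Identify $Z$ with a closed subset of $\calN$ or of $\Rw$.
For every open $U$, the set $\{x\mid\Theta_x\cap U\neq\emptyset\}$ is open.
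So $x\mapsto X_x$ is a Borel function into $\calF(\calN)$ or $\calF(\Rw)$.
By Proposition~\ref{p:homeo} it reduces $R$ to homeomorphism.

For a $\bfSig^1_2$ quasi-order $R$, the same argument shows that $x\mapsto Y_x$ is a Borel function into
$\calF(\Rw)$. By Proposition~\ref{p:emb} it reduces $R$ to embeddability.
\end{proof}

In particular, homeomorphism of closed subsets of $\calN$ lies strictly above all analytic equivalence relations,
such as uniform homeomorphism of Polish metric spaces or isomorphism of separable Banach spaces.
A single homeomorphism class can already be as complex as possible.

\begin{corollary}\label{c:class}
There is a zero-dimensional Polish space $X$ such that $\{Y\in\calF(\calN)\mid Y\cong X\}$ is
$\bfSig^1_2$-complete under Borel reductions.
\end{corollary}

\begin{proof}
Let $B\subseteq\calC$ be $\bfSig^1_2$-complete and let $b\in B$.
Define $xRy$ iff $x=y$ or $x,y\in B$. This is a $\bfSig^1_2$ equivalence relation, and for the
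reduction from Theorem~\ref{th:polish} we have $X_x\cong X_b$ iff $x\in B$.
\end{proof}

The next result extends Theorem~\ref{th:polish} to all levels $\bfPi^1_\alpha$ of the hyperprojective hierarchy.
We state it for families of spaces, so that no coding of $\bfPi^1_\alpha$ sets has to be chosen.

\begin{theorem}\label{th:hyper}
Let $\alpha$ be a countable ordinal.
\begin{enumerate}
\item An equivalence relation $R$ on $\calC$ is $\bfSig^1_{\alpha+2}$ iff there is a set
$A\in\bfPi^1_\alpha(\calC\times\calN)$ such that $xRy\Leftrightarrow A_x\cong A_y$ for all $x,y$.
\item A quasi-order $R$ on $\calC$ is $\bfSig^1_{\alpha+2}$ iff there is a set
$A\in\bfPi^1_\alpha(\calC\times\calH)$ such that $xRy\Leftrightarrow A_x\preceq A_y$ for all $x,y$.
\end{enumerate}
\end{theorem}

\begin{proof}
If such a set $A$ exists, then $R$ is $\bfSig^1_{\alpha+2}$ by Proposition~\ref{p:upper}.
Conversely, a $\bfSig^1_{\alpha+2}$ quasi-order has a presentation with $Q\in\bfPi^1_\alpha(\calN)$
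by Proposition~\ref{p:pres}. Apply Lemma~\ref{l:family} to the spaces $X_x$ for (1) and to the spaces $Y_x$ for (2).
Embed $Z$ into $\calN$ or $\calH$, respectively, and put $A:=\Theta\cap(\calC\times Z')$.
This set is $\bfPi^1_\alpha$, and it has the required property by Propositions~\ref{p:homeo} and~\ref{p:emb}.
\end{proof}

For example, homeomorphism of coanalytic subsets of $\calN$ realizes every $\bfSig^1_3$ equivalence relation.
We end the section with an effective form of Theorem~\ref{th:polish}(1).
As usual, $[T]$ is the set of infinite branches of a tree $T\subseteq\omega^*$, and $T$ is {\em pruned}
if each of its nodes lies on such a branch.

\begin{theorem}\label{th:eff}
For every lightface $\Sigma^1_2$ equivalence relation $E$ on $\omega$ there is a uniformly decidable sequence of
pruned trees $T_n\subseteq\omega^*$ such that $mEn$ iff $[T_m]\cong[T_n]$.
\end{theorem}

\begin{proof}
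Let $x_n:=0^n1^\omega$. Define $xRy$ iff $x=y$ or $(x,y)=(x_m,x_n)$ for some $m,n$ with $mEn$.
Then $R$ is the projection of a lightface $\Pi^1_1$ set $W\subseteq\calC^3$.
By the normal form for such sets, there is a decidable tree $J$ such that $p\notin W$ iff
$\exists z\in\calN\,\forall n\;(p|n,z|n)\in J$.
For words $s$ of length $n$ put $V_s:=\{p\mid(p|n,s)\in J\}$. This gives a presentation of $R$ with $Q=\calN$.
A continuous function $\calC\to\omega$ is given by a finite table, and the condition of Definition~\ref{d:test}
is now decidable. So the colours can be enumerated in such a way that the relation $j<m_{x_n}(\sigma,i)$ is decidable.

Code the sites by words: a word $s$ by $\hat s:=(0,2s(0),\dots,2s(|s|-1))$, the site $r_k$ by $\hat r_k:=10^k$,
and $*$ by $\hat *:=(2)$. Map $X_{x_n}$ into $\calN$ by
\[
 z\mapsto(0,2z(0),2z(1),\dots),\qquad \infty\mapsto10^\omega,\qquad
 ((\sigma,i,j),\xi)\mapsto\hat\sigma\cdot(2\langle i,j\rangle+1)\cdot\xi,
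\]
where $\langle\cdot,\cdot\rangle$ is a computable pairing function and the dot denotes concatenation.
The points mapped to extensions of $\hat s$ and of $\hat r_k$ are those of $\rho^{-1}(U_s)$ and $\rho^{-1}(U^k)$,
respectively. So the map is an embedding, and its range is closed.
The tree $T_n$ of initial segments of points in the range is pruned and decidable uniformly in $n$.
It remains to apply Proposition~\ref{p:homeo}.
\end{proof}

Since the spaces $[T_n]$ are uniformly computable Polish spaces, the homeomorphism problem for computable
Polish spaces is $\Sigma^1_2$-hard.

\section{Final Remarks}\label{sec:final}

Each of the spaces $X_x$ in the proof of Theorem~\ref{th:polish} consists of a locally compact open set,
one further point, and a closed copy of $\calN$. The copy of $\calN$ cannot be avoided.
By a theorem of Hurewicz \cite[Theorem 7.10]{ke95}, a Polish space without such a copy is $\sigma$-compact,
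and for these spaces the complexity drops.

\begin{proposition}
Let $T$ be a Polish space, and let $A\subseteq T\times\calH$ be a Borel set whose sections are $\sigma$-compact and Polish.
Then the relation $A_a\cong A_b$ is analytic.
\end{proposition}

\begin{proof}
We use the notation from the proof of Proposition~\ref{p:upper}.
Consider the set of all $(G,a,b,\xi)$ such that $\xi\in A_a$ and $f_G(\xi)$ is undefined or lies outside $A_b$.
This set is Borel. For fixed $G,a,b$, its section is obtained from $A_a$ by removing the $G_\delta$ set
$f_G^{-1}(A_b)$, so it is $\sigma$-compact. By the Arsenin--Kunugui theorem \cite[Theorem 18.18]{ke95},
its projection along $\xi$ is Borel. Hence $\Psi$ is Borel, and the formula for $A_a\cong A_b$ is analytic.
\end{proof}

Theorem~\ref{th:hyper} does not determine the complexity for the dual levels $\bfSig^1_\alpha$.
For analytic families of spaces, for instance, homeomorphism is $\bfSig^1_3$ by Proposition~\ref{p:upper},
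while our construction realizes only the $\bfSig^1_2$ equivalence relations.
We do not know whether every $\bfSig^1_3$ equivalence relation arises from an analytic family.

\begin{thebibliography}{ScS15b}

\bibitem[CG01]{cg01}
R.~Camerlo and S.~Gao.
The completeness of the isomorphism relation for countable Boolean algebras.
\emph{Transactions of the American Mathematical Society}, 353 (2001), 491--518.

\bibitem[FLR09]{flr09}
V.~Ferenczi, A.~Louveau and C.~Rosendal.
The complexity of classifying separable Banach spaces up to isomorphism.
\emph{Journal of the London Mathematical Society}, 79 (2009), 323--345.

\bibitem[Ga09]{ga09}
S.~Gao.
\emph{Invariant Descriptive Set Theory.}
CRC Press, Boca Raton, 2009.

\bibitem[GK03]{gk03}
S.~Gao and A.S.~Kechris.
On the classification of Polish metric spaces up to isometry.
\emph{Memoirs of the American Mathematical Society}, 161 (2003), no.~766.

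\bibitem[HH24]{hh24}
M.~Harrison-Trainor and E.~Haydar.
Measuring the complexity of characterizing $[0,1]$, $S^1$, and $\mathbb{R}$ up to homeomorphism.
arXiv preprint, 2024.

\bibitem[Ke95]{ke95}
A.S.~Kechris.
\emph{Classical Descriptive Set Theory.}
Springer, New York, 1995.

\bibitem[Kr59]{kr59}
G.~Kreisel.
Interpretation of analysis by means of constructive functionals of finite types.
In: \emph{Constructivity in Mathematics} (A.~Heyting, Ed.), North-Holland, Amsterdam, 1959, 101--128.

\bibitem[Ku]{ku}
V.~Kulikov.
Classification and non-classification of homeomorphism relations.
arXiv preprint.

\bibitem[LR05]{lr05}
A.~Louveau and C.~Rosendal.
Complete analytic equivalence relations.
\emph{Transactions of the American Mathematical Society}, 357 (2005), 4839--4866.

\bibitem[No81]{no81}
D.~Normann.
Countable functionals and the projective hierarchy.
\emph{Journal of Symbolic Logic}, 46 (1981), 209--215.

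\bibitem[Ro05]{ro05}
C.~Rosendal.
Cofinal families of Borel equivalence relations and quasiorders.
\emph{Journal of Symbolic Logic}, 70 (2005), 1325--1340.

\bibitem[ScS15a]{scs15a}
M.~Schr\"oder and V.~Selivanov.
Some hierarchies of qcb$_0$-spaces.
\emph{Mathematical Structures in Computer Science}, 25 (2015), 1799--1823.

\bibitem[ScS15b]{scs15b}
M.~Schr\"oder and V.~Selivanov.
Hyperprojective hierarchy of qcb$_0$-spaces.
\emph{Computability}, 4 (2015), 1--17. Theorem numbers refer to the arXiv version of April 2014.

\bibitem[Zi16]{zi16}
J.~Zielinski.
The complexity of the homeomorphism relation between compact metric spaces.
\emph{Advances in Mathematics}, 291 (2016), 635--645.

\end{thebibliography}
\end{document}
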